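# Serre weight sheaves and locality of patched modules for GL₂ over an arbitrary p-adic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let p > 2 and let K/ℚₚ be any finite extension. We prove a vanishing theorem for the Breuil–Kisin resolutions of the tame potentially Barsotti–Tate deformation rings and of the non-Steinberg components of the Emerton–Gee stack for GL₂. It implies that their normalizations are Cohen–Macaulay. We then identify the minimal patched module of every non-Steinberg Serre weight with the pushforward of a square root of the canonical bundle. This gives a local formula for Serre weight multiplicities, and the locality assertion of Breuil's lattice conjecture, with no restriction on ramification and no genericity hypothesis.

## 1. Introduction

Let $p>2$. Let $K/\mathbb Q_p$ have residue field $k$, ramification index $e$ and residue degree $f$. Let $\mathbb F$ be a large finite field and $W=W(\mathbb F)$. Fix $\bar\rho:G_K\to \mathrm{GL}_2(\mathbb F)$, with lifting ring $R^\square$ over $W$.

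For a tame inertial type $\tau$, let $R^\tau$ be the potentially Barsotti–Tate quotient of $R^\square$ and $\sigma(\tau)$ the associated representation of $\mathrm{GL}_2(k)$. For a non-Steinberg Serre weight $\sigma$, let $\mathcal X(\sigma)$ be the corresponding component of the reduced Emerton–Gee stack, and $R_\sigma$ the quotient of $R^\square$ versal to it. We use the normalizations of [CEGS3].

The categorical $p$-adic Langlands conjecture [EGH] predicts a sheaf on $\mathcal X(\sigma)$ which pulls back to the patched module of $\sigma$. Kansal and Savoie [KS] studied the singularities of $\mathcal X(\sigma)$ with a view to finding this sheaf, which they expect to be the pushforward of a self-dual line bundle. We construct such a sheaf for every $K$ and prove that it gives the patched module at minimal level.

### Previous results

* For $K$ **unramified** and $p\ge7$, Le Hung–Mézard–Morra [LHMM] showed that the normalization of $R^\tau$ has rational singularities. For $K$ unramified and $p>3$, [KS] proved the analogue for $\mathcal X(\sigma)$ and, extending [GKKSW], classified the smooth, normal and Gorenstein components.
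* For $K$ **unramified and $\bar\rho$ generic**, Emerton–Gee–Savitt [EGS] determined the patched modules of tame types and proved Breuil's lattice conjecture [Br]. Chan [Ch] treats higher weights, again under genericity hypotheses.
* For $K=\mathbb Q_p$, locality follows from the $p$-adic Langlands correspondence; see [DEG] for its categorical form. Emerton and Bao [Bao] use $q$-expansions to show that crystalline deformation rings become Cohen–Macaulay on adjoining $a_p$.
* For **ramified** $K$, one knows the components and generic reducedness ([Ki], [Im], [CEGS1–3]), and the singularities of ordinary rings [Sn].

### New results

There is a proper birational map $\pi:\mathcal Y_\sigma\to\mathcal X(\sigma)$ from a stack of Breuil–Kisin modules (§4). It carries a function $T$, the trace of Frobenius on the Dieudonné module. It also carries an explicit line bundle $\mathcal L$ whose square is the canonical bundle over each versal ring. Put
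$$\mathcal L(\sigma)=\pi_*\mathcal L,$$
and write $\mathcal L(\sigma)_{\bar\rho}$ for its pullback to $R_\sigma$.

**Theorem A.** *Let $\sigma$ be non-Steinberg.*

1. *$R^i\pi_*\mathcal L^n=0$ for $i>0$ and $n\ge0$. The normalization of $\mathcal X(\sigma)$ is Cohen–Macaulay, and is resolution-rational in the sense of [KS].*
2. *The normalization of $R_\sigma$ is $R_\sigma[T]$.*
3. *$\mathcal L(\sigma)_{\bar\rho}$ is a self-dual maximal Cohen–Macaulay module of rank one.*

**Theorem B.** *For every tame $\tau$, the normalization of $R^\tau$ is Cohen–Macaulay with reduced special fibre. For scalar $\tau$ it is $R^\tau[T]$.*

Let $R_\infty$ be a power series ring over $R^\square$, and let a subscript $\infty$ denote base change to it. For a stable $W$-lattice $\Theta\subset\sigma(\tau)$ with central character $\zeta$, put $\Theta^\dagger=\mathrm{Hom}_W(\Theta,W)\otimes(\zeta\circ\det)$. This is again a lattice in $\sigma(\tau)$.

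A *minimal self-dual patching functor* is a $W$-linear exact functor $M$ from finite $W[\mathrm{GL}_2(k)]$-modules to finite $R_\infty$-modules satisfying the following, for all tame $\tau$ and all $\Theta\subset\sigma(\tau)$.

* **(M1)** $M(\Theta)$ is maximal Cohen–Macaulay over $R^\tau_\infty$, of rank one at each generic point.
* **(M2)** For non-Steinberg $\sigma$, $M(\sigma)$ is maximal Cohen–Macaulay over $R_{\sigma,\infty}$.
* **(M3)** $M(\Theta^\dagger)\cong\mathrm{Hom}(M(\Theta),\omega_{R^\tau_\infty})$.

Taylor–Wiles–Kisin patching at minimal level produces such functors (§7).

**Theorem C (main theorem).** *Let $M$ be a minimal self-dual patching functor.*

1. *$M(\sigma)\cong\mathcal L(\sigma)_{\bar\rho}\otimes_{R^\square}R_\infty$ for every non-Steinberg $\sigma$.*
2. *For every tame $\tau$, the restriction of $M$ to lattices in $\sigma(\tau)$ is $M_0\otimes_{R^\square}R_\infty$. Here $M_0$ is a functor to $R^\tau$-modules which, up to isomorphism, depends only on $\bar\rho$ and $\tau$.*

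**Corollary D.** *In the global setting of §7, let $\sigma$ be a non-Steinberg Serre weight of $\bar\rho$. Let $\mu$ be its multiplicity in the $\mathrm{GL}_2(\mathcal O_K)$-socle of the mod $p$ Hecke eigenspace.*

1. *$\mu=\dim\mathcal L(\sigma)_{\bar\rho}\otimes\mathbb F$. In particular, $\mu$ is a local invariant.*
2. *$\mu=1$ if and only if $\mathcal X(\sigma)$ is normal and Gorenstein at $\bar\rho$.*
3. *If $K/\mathbb Q_p$ is totally ramified, $\bar\rho$ is absolutely irreducible and $\sigma$ is a character, then $\mu\ge p^{\,e/(p+1)-5/2}$.*

*Moreover, for an eigenform of parallel weight two which is potentially Barsotti–Tate of tame type $\tau$, the lattice in $\sigma(\tau)$ cut out by completed cohomology depends only on the local Galois representation at $p$.*

By (2), the classification in [KS] is a classification of mod $p$ multiplicity one. We do not treat $p=2$, Steinberg weights, wild types or non-minimal level, and we do not construct the full functor of [EGH].

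### Method

The vanishing theorem uses Kempf's Koszul method [Ke], which [LHMM] applied over $(\mathbb P^1)^f$. We apply it over the whole affine flag variety, using an elementary bound suggested by Borel–Weil–Bott theory for loop groups [Te]. The proof of Theorem A(2) borrows the action of symmetric polynomials on global Weyl modules [CP].

Determining a patched module from self-duality and a class group is due to Manning [Ma]. Here the class groups can have 2-torsion, so self-duality is not enough. We show that this torsion is detected in codimension two, where exactness of $M$ removes the ambiguity.

## 2. Cohomology on the affine flag variety

Let $\mathfrak o=\mathbb F[[u]]$, and let $\varphi$ be the coefficient-linear map $u\mapsto u^p$. In $\mathbb F((u))^2$ consider the lattices
$$L_0=\langle v_1,v_2\rangle,\qquad L_1=\langle v_1,uv_2\rangle,\qquad L_{n+2}=uL_n.$$
Let $P_n\subset L\mathrm{SL}_2$ be the stabilizer of $L_n$, and put $I=P_0\cap P_1$. The character $\chi_n=L_n/L_{n+1}$ of $I$ has degree one on $P_n/I=\mathbb P^1$, and $\chi_{n+1}=\chi_n^{-1}$.

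Put $\mathbf I=I^f$ and $\mathrm{Fl}=(L\mathrm{SL}_2/I)^f$, with factors indexed by $j\in\mathbb Z/f$. We identify rational $\mathbf I$-modules with the associated sheaves on $\mathrm{Fl}$.

Let $\lambda_{j,n}$ be the inverse determinant bundle of the tautological lattice $L_{j,n}$, so that $\chi_{j,0}=\lambda_{j,1}\lambda_{j,0}^{-1}$. A product of nonnegative powers of the $\lambda_{j,n}$ is called *dominant*. Its *Plücker sections* are the polynomials in Plücker coordinates of the appropriate multidegree.

We use two facts from [Fa]. The ind-scheme $\mathrm{Fl}$ is the union of its reduced Schubert varieties. The Bott–Samelson resolution $\theta$ of a Schubert variety satisfies $R\theta_*\mathcal O=\mathcal O$.

Let $X=P_{s_1}\times^{\mathbf I}\cdots\times^{\mathbf I}P_{s_l}/\mathbf I$ be a Bott–Samelson variety, and let $X'\subset X$ be the fibre over the base point of $P_{s_1}/\mathbf I$. The cohomology of $X$ agrees with that of its Schubert variety.

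The *size* of the character $\prod_j\chi_{j,0}^{a_j}$ is $\sum|a_j|$. A module has size $\le n$ if all its weights do.

**Lemma 2.1.** *If $U$ has size $\le n$, then $H^i(X,U)=0$ for $i>n/2$, and $H^i(X,U(-X'))=0$ for $i>(n+1)/2$.*

*Proof.* For a character of degree $a$ on $P_s/\mathbf I$, the weights of $H^0$ have degrees in $[-a,a]$, and those of $H^1$ have degrees in $[a+2,-a-2]$. Exponents in the other factors do not change. By the Leray spectral sequence, $H^i(X,U)$ has size $\le n-2i$. This proves the first claim. For the second, note that after twisting by $\mathcal O(-1)$ only characters of size at least one have nonzero $H^1$ on $\mathbb P^1$. ∎

Let $H=M_2(\mathbb F((u)))^f$, with the action $(g\cdot b)_j=g_jb_j\varphi(g_{j-1})^{-1}$. Let $\Lambda=\bigoplus\Lambda_j\subset H$ be an $\mathbf I$-stable $\mathfrak o$-lattice. For large $N$, its translates form a subbundle $\mathcal V\subset X\times H_N$ of finite corank, where $H_N=u^{-N}M_2(\mathfrak o)^f$. The bundle $\mathcal V$ is the product of a bundle of finite rank with the constant space $u^NM_2(\mathfrak o)^f$. Hence $A_X=H^0(\mathcal V,\mathcal O)$ is finite over $\mathbb F[H_N]$. Duals of lattices, written $(\ )^*$, are continuous $\mathbb F$-duals.

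**Proposition 2.2.** *Let $\mathcal N$ be dominant. Then $H^i(\mathcal V,\mathcal N)=0$ for $i>0$, the map $A_X\to A_{X'}$ is surjective, and Plücker sections span $H^0(X,\mathcal N)$.*

*Proof.* Put $\mathcal Q=H_N/\mathcal V$, and choose $n$ with $H_N\subset u^{-n}\mathcal V$. A linear retraction $H\to H_N$ makes $\mathcal Q$ a direct summand of $u^{-n}\mathcal V/\mathcal V$. The latter bundle is associated with $u^{-n}\Lambda/\Lambda$, which has size $\le2$. So $\bigwedge^a\mathcal Q^*$ is a direct summand of a bundle of size $\le2a$.

The Koszul resolution of $\mathcal O_{\mathcal V}$ has the term $\bigwedge^a\mathcal Q^*\otimes\mathbb F[H_N]$ in homological degree $a$. Lemma 2.1 therefore gives
$$H^i(\mathcal V,U)=0\qquad\text{for $U$ of size $\le c$ and $i>c/2$.}\tag{2.1}$$
It also gives $H^1(\mathcal V,\mathcal O(-X'))=0$, which proves the surjectivity.

Now let $L$ be a tautological lattice. Choose constant lattices $V^-\subset L\subset V^+$, and let $q$ be the rank of $L/V^-$. The bundle $\lambda=\bigwedge^q(L/V^-)^*$ has a left resolution with terms
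$$\Gamma^c\big((V^+/L)^*\big)\otimes{\textstyle\bigwedge}^{q-c}(V^+/V^-)^*,$$
where $\Gamma$ denotes divided powers. The retraction argument shows that the $c$-th term is a summand of a bundle of size $\le c$.

Tensoring these resolutions gives a resolution of $\mathcal N$ with the same property, whose zeroth term is trivial and supplies the Plücker sections. Now (2.1) gives the vanishing, and Lemma 2.1 gives the last claim. ∎

**Corollary 2.3.** *Let $b\in H(\overline{\mathbb F})$. In any Schubert variety, the locus $\{x:b\in\mathcal V_x\}$ has $H^1_{\text{ét}}(-,\mathbb Z/2)=0$.*

*Proof.* We have $A_X=H^0(P_{s_1}/\mathbf I,A_{X'})$, and $A_X\to A_{X'}$ is surjective. So
$$P_{s_1}\times^{\mathbf I}\operatorname{Spec}A_{X'}\longrightarrow\operatorname{Spec}A_X$$
is a closed immersion into $\mathbb P^1\times\operatorname{Spec}A_X$ followed by the projection, and it is its own Stein factorization. Each geometric fibre is thus topologically a point or $\mathbb P^1$.

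The map $\mathcal V\to\operatorname{Spec}A_X$ is a composite of maps locally of this form. By proper base change, its geometric fibres have no $H^1(-,\mathbb Z/2)$. The same holds for $\mathcal V\to H_N$, since $\operatorname{Spec}A_X\to H_N$ is finite. Finally $\theta$ has connected fibres, so pullback along it is injective on $H^1$. ∎

Let $\mathfrak i\subset M_2(\mathfrak o)$ consist of the matrices which are upper triangular mod $u$. Write $x,y$ for their diagonal entries mod $u$, and put $\Pi=\left(\begin{smallmatrix}0&1\\u&0\end{smallmatrix}\right)$. In $\mathfrak i$ we have
$$\{x=0\}=M_2(\mathfrak o)\,\mathrm{diag}(u,1),\quad \{y=0\}=\mathrm{diag}(1,u)M_2(\mathfrak o),\quad\{x=y=0\}=\mathfrak i\Pi.\tag{2.2}$$

**Lemma 2.4.** *The $m$ equations $\det A\equiv0\bmod u^m$ form a regular sequence on $M_2(\mathfrak o)$ and on $\mathfrak i$. Their zero scheme is geometrically integral and normal in $M_2(\mathfrak o)$, and reduced in $\mathfrak i$.*

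*Proof.* Let $m\ge1$, and let $J_m\subset M_2(\mathfrak o/u^m)$ be the zero scheme. The open set $A(0)\ne0$ is smooth and irreducible of dimension $3m$. Its complement is a point if $m=1$, and is $J_{m-2}\times\mathbb A^4$ otherwise. By induction the complement has dimension $\le3m-2$. This proves the claims for $M_2(\mathfrak o)$.

On $\mathfrak i$ the first equation is $xy=0$. By (2.2) and the previous case, the zero scheme has codimension $m$ and is generically reduced. ∎

We need two kinds of $\mathbf I$-stable lattices, with $c_j\in\mathbb Z$ and $\varepsilon_j\in\{0,1\}$:

* *spherical*: $\Lambda_j=M_2(\mathfrak o)z_j$, with $z_j=u^{c_j}\mathrm{diag}(u^{r_j},1)$ and $0\le r_j\le p$;
* *Iwahori*: $\Lambda_j=\mathfrak iz_j$, with $z_j=u^{c_j}\Pi^{\varepsilon_j}\mathrm{diag}(u^{r_j-1},1)$ and $1\le r_j\le p$.

A spherical lattice carries the invariant function $T=\operatorname{tr}(\bar b_{f-1}\cdots\bar b_0)$, where $\bar b_j=u^{-c_j}b_j\bmod u$.

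**Proposition 2.5.** *If $\Lambda$ is spherical, then $T$ generates $A_X$ as an algebra over $\mathbb F[H_N]$.*

*Proof.* We may take $c_j=0$. Everything is graded by $\mathbf d\in\mathbb N^f$. By Nakayama's lemma, it suffices to show that powers of $T$ span the finite-dimensional space $C=A_X/H_N^*A_X$.

*Step 1: removing the determinant.* Let $B$ be the quotient of $\mathbb F[\Lambda]$ by all coefficients of all $\det b_j$. These are invariant, come from $\mathbb F[H_N]$, and form a regular sequence. Their Koszul complexes and Proposition 2.2 show that $H^{>0}(X,B)=0$ and that $\bar A=H^0(X,B)$ is the corresponding quotient of $A_X$. Thus $C=\bar A/H_N^*\bar A$.

Let $\Sigma_d=\mathbb F[\vartheta_1,\dots,\vartheta_d]$ be the ring of symmetric polynomials in $t_1,\dots,t_d$, with $\vartheta_i$ elementary. For a finite free $\mathfrak o$-module $L$, it acts on $\mathrm{Sym}^dL^*$, with $t_i$ acting as $u$ in the $i$-th factor. This module is a finite sum of copies of the graded dual $\Sigma_d^*$. Indeed, its graded dual $\Gamma^dL$ is a sum of rings $\Sigma_{d_1}\otimes\cdots\otimes\Sigma_{d_n}$, each free over $\Sigma_d$.

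Write $\Lambda_j=L_0\otimes_{\mathfrak o}L'_j$, with $L'_j$ a lattice of row vectors. By Lemma 2.4, pullback along $L_0\times L'_j\to\Lambda_j$ embeds $B_{\mathbf d}$ in
$$\tilde B_{\mathbf d}=\bigotimes_j\mathrm{Sym}^{d_j}L_0^*\otimes\mathrm{Sym}^{d_j}L_j'^*.$$
The map $\Gamma^dL_0\otimes_{\Sigma_d}\Gamma^dL'_j\to\Gamma^d\Lambda_j$ is injective: its source is free, and it is generically an isomorphism by Galois descent. So $B_{\mathbf d}$ is exactly the subspace on which the two actions of $\Sigma=\bigotimes_j\Sigma_{d_j}$ agree.

It follows that $B_{\mathbf d}$ is a finite sum of copies of $\Sigma^*$. It also has a right resolution by the Koszul complex of the operators $\vartheta_{j,i}\otimes1-1\otimes\vartheta_{j,i}$ on $\tilde B_{\mathbf d}$.

*Step 2: a limit functor.* For finite-dimensional $U$ put $h^i(U)=\varprojlim H^i(X,U)$, the limit being over Schubert varieties. Extend $h$ to rational modules by colimits. This is a cohomological functor, and it can be computed after pushing forward along any $\mathrm{Fl}\to L\mathrm{SL}_2^f/P_s$.

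A nontrivial character has negative degree for some $s$, and pushing forward then lowers its size by two or kills it. By induction, $h$ preserves finite-dimensionality, and hence satisfies the Künneth formula. The same induction shows that, for a single factor, $h$ kills odd characters.

*Step 3: a single factor.* Put $S_n^c=\mathrm{Sym}^cL_n^*$. We claim that
$$h(S_n^c\otimes\chi_n^a)=0\quad(-c\le a<c),\qquad h(S_n^c\otimes\chi_n^c)=\mathbb F\ \text{ in degree }0.\tag{2.3}$$
The case $c=0$ is clear. We induct on $c$, using
$$0\to S_n^{c-1}\otimes\chi_n^{-1}\to S_n^c\to S_{n+1}^c\to0.$$
If $U$ is a character of size $\le c-2$, then $h(S_n^c\otimes U)\to h(S_{n+1}^c\otimes U)$ is bijective for every $n$. The composite $S_n^c\to S_{n+2}^c\cong S_n^c$ is $\vartheta_c$, which is locally nilpotent. So these groups vanish. The case $|a|=c-1$ follows by parity.

The kernel of $\mathrm{Sym}^c(L_n/uL_n)\to\chi_n^c$ has no cohomology on $P_n/I$, and its weights are $-c,\dots,c-2$. Since $S_n^c$ is a $P_n$-module, this gives the case $a=-c$. Finally $\chi_n^c=\chi_{n+1}^{-c}$, so the exact sequence gives the case $a=c$.

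*Step 4: $h(B)=\mathbb F[T]$, in degree zero.* By Künneth,
$$h(\tilde B_{\mathbf d})=\bigotimes_jh\big(S_0^{d_j}\otimes\mathrm{Sym}^{d_{j+1}}L_{j+1}'^*\big).$$
If $\mathbf d$ is not constant, then some $d_{j+1}<d_j$, and this vanishes by (2.3). Hence $h(B_{\mathbf d})=0$.

Suppose all $d_j=c$. For $U$ of size $\le c$, (2.3) shows that $h(S_0^c\otimes U)$ lies in degree zero. Evaluation at the base point of the flag variety and at $v_2\in L_0$ identifies it with the $\chi_0^c$-weight space of $U$, as one checks on characters. For $U=\mathrm{Sym}^cL_{j+1}'^*$ this weight space is $\Sigma_c^*$, for the action of $\Sigma_c$ on $U$.

Loop rotation grades this space, with $u$ of degree $p$ on $L_0$ and of degree $1$ on $L'_{j+1}$. This is compatible with the action of $I$ because $\varphi(u)=u^p$. So $\vartheta_i$ acting on $S_0^c$ induces multiplication by an element $g_{j+1,i}\in\Sigma_c$ of degree $pi$.

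Thus $h(B_{\mathbf d})$ is the Koszul cohomology of $\Sigma^*$ for the elements $g_{j+1,i}-\vartheta_{j,i}$. As $pi>i$, these form a regular system of parameters at the origin. So $h(B_{\mathbf d})$ is one-dimensional and lies in degree zero. It is spanned by $T^c$, which is nonzero at $b_j=\mathrm{diag}(0,1)$.

*Step 5: conclusion.* Let $\mathfrak n\subset\Sigma$ be the augmentation ideal. Put $d=\sum d_j$ and $U=B_{\mathbf d}[\mathfrak n]$, which is finite-dimensional of size $\le2d$. The Koszul complex of the $\vartheta_{j,i}$ on $B_{\mathbf d}$ is a right resolution of $U$ of length $d$. Its terms are acyclic for both $h$ and $H^*(X,-)$. Therefore
$$h^d(U)=h^0(B_{\mathbf d})/\mathfrak n,\qquad H^d(X,U)=\bar A_{\mathbf d}/\mathfrak n.$$
By the second part of Lemma 2.1, the transition maps defining $h^d(U)$ are surjective. So $\bar A_{\mathbf d}=h^0(B_{\mathbf d})+\mathfrak n\bar A_{\mathbf d}$.

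The subspace $(H_N^*\bar A)_{\mathbf d}$ is $\Sigma$-stable, since $\vartheta_i(\ell g)=\ell\,\vartheta_i(g)+(u\ell)\,\vartheta_{i-1}(g)$ for linear $\ell$. As $\mathfrak n$ acts nilpotently on $C_{\mathbf d}$, the space $h^0(B_{\mathbf d})$ spans $C_{\mathbf d}$. ∎

## 3. Moduli of lattices

Let $\mathcal R$ be the stack over $\mathbb F$ of rank two étale $\varphi$-modules $D=(D_j)$, with Frobenius matrices $b_j:\varphi^*D_{j-1}\to D_j$.

Fix a spherical or Iwahori lattice $\Lambda$ and an integer $m\ge0$. Write $b_j=A_jz_j$, and let $\Lambda^\circ\subset\Lambda$ be the locus where each $\det A_j$ is $u^m$ times a unit. Let $\tilde{\mathbf I}$ be the Iwahori subgroup of $\mathrm{GL}_2(\mathfrak o)^f$, and put
$$\mathcal Y=[\Lambda^\circ/\tilde{\mathbf I}].$$
This stack classifies étale $\varphi$-modules with lattice chains $L_{j,\bullet}$ for which Frobenius lies in $\Lambda^\circ$. By [PR, §2], it is of finite type, and $\mathcal Y\to\mathcal R$ is representable and projective.

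Suppose $\mathcal Y$ factors through a closed algebraic substack $\mathcal Z\subset\mathcal R$ of finite type. Let $(R,\mathfrak m)$ be a Noetherian versal ring to $\mathcal Z$ at an $\mathbb F$-point, and put $Y=\mathcal Y\times_{\mathcal Z}\operatorname{Spec}R$. Since $R$ is a completed local ring of a smooth chart, $Y\to\mathcal Y$ is a regular morphism. So the local properties in Lemma 2.4 pass to $Y$.

The lattices $\det L_{j,0}$ are uniquely determined by $D$, over any base $A$. Indeed, two choices differ by elements $g_j\in A((u))^\times/A[[u]]^\times$ with $g_j=\varphi(g_{j-1})$. Considering valuations and polar parts gives $g_j=1$.

The moduli space of these rank one lattices is therefore a proper monomorphism to $\operatorname{Spec}R$, so it is $\operatorname{Spec}R'$ for a quotient $R'$. Over the rings $R_a=R'/\mathfrak m^a$, choose compatible bases of $D$ whose determinants generate these lattices. Then $Y_a=Y\otimes R/\mathfrak m^a$ is closed in $\mathrm{Fl}\times\operatorname{Spec}R_a$.

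By formal GAGA, dominant line bundles and their Plücker sections are defined on $Y$. In particular these bundles are globally generated.

**Theorem 3.1.**

1. *$H^i(Y,\mathcal N)=0$ for $i>0$ and $\mathcal N$ dominant.*
2. *If $\Lambda$ is spherical, then $T$ generates $H^0(Y,\mathcal O)$ as an $R$-algebra.*
3. *The geometric closed fibre of $Y$ has $H^1_{\text{ét}}(-,\mathbb Z/2)=0$.*

*Proof.* Part (3) is Corollary 2.3.

For the other parts, fix $a$. A sufficiently small $u$-adic change in the $b_j$ over $R_a$ is realized by a change of basis congruent to $1$ mod $u$ [PR, Prop. 2.2]. So we may assume that the entries of the $b_j$ are Laurent polynomials. Choose a Schubert variety $X$ with $Y_a\subset X\times\operatorname{Spec}R_a$.

Take $N$ large, and let $S\subset H_N$ be the space of Laurent polynomial matrices with exponents in $[-N,N)$. Let $S^\circ\subset S$ be the locally closed subscheme defined by our determinant conditions, and put $\mathcal V^\circ=\mathcal V\times_{H_N}S^\circ$.

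By Lemma 2.4, $\mathcal V^\circ$ is obtained from the vector bundle $\mathcal V\times_{H_N}S$ by imposing a regular sequence of functions on $S$ and inverting one more such function. So the Koszul complex transfers the vanishing in Proposition 2.2, and the generation in Proposition 2.5, to $\mathcal V^\circ$.

There is a map $\mathcal V^\circ\to\mathcal Y$ over $\mathcal R$. Hence $\mathcal V^\circ$ lies over the closed subscheme $S'=S^\circ\times_{\mathcal R}\mathcal Z$, as does $\operatorname{Spec}R_a$. Let $B'$ be a power series ring over the completed local ring of $S'$ at this point, with enough variables to give a surjection $B'\to R_a$.

By versality, $R\to R_a$ lifts to $R\to B'$ compatibly with the maps to $\mathcal Z$. The inclusion of $Y_a$ in the formal completion of $Y$ therefore factors as
$$Y_a\longrightarrow\widehat{\mathcal V^\circ_{B'}}\longrightarrow\widehat Y.$$
The two versions of $\mathcal N$ on the middle term differ by a line bundle from the local base, so they are isomorphic.

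By flat base change, $H^i(Y,\mathcal N)\to H^i(Y_a,\mathcal N)$ is zero for $i>0$. In the spherical case, the image of $H^0(Y,\mathcal O)$ in $H^0(Y_a,\mathcal O)$ lies in the image of $R[T]$. These statements hold for all $a$. The theorem on formal functions and Nakayama's lemma now give (1) and (2). ∎

Define
$$\mathcal L=\bigotimes_j\lambda_{j-1,0}^{\,p-r_j}\otimes\lambda_{j-1,1}^{\,r_j-1}.\tag{3.1}$$
This bundle is dominant when all $r_j\ge1$.

Put $N_r=\langle u^{-r}v_1,v_2\rangle$. In the Bruhat–Tits tree, $N_0,\dots,N_p$ form the segment from $\varphi^*L_0$ to $\varphi^*L_{-1}$.

**Lemma 3.2.** $\omega_Y\cong\mathcal L^2$.

*Proof.* We ignore characters of $\tilde{\mathbf I}$ that factor through determinants, as they are trivial on $Y$.

For large $n$, the group $G_n=1+u^nM_2(\mathfrak o)^f$ acts freely on $\Lambda^\circ$, with the same orbits as for left multiplication [PR, Prop. 2.2]. So $\mathcal Y=[(G_n\backslash\Lambda^\circ)/(\tilde{\mathbf I}/G_n)]$. For $n'\gg n$, the map $\Lambda^\circ/u^{n'}\Lambda\to G_n\backslash\Lambda^\circ$ is an equivariant torsor under the bundle $(\operatorname{Lie}G_n)b/u^{n'}\Lambda$. Its source is open in a complete intersection in a vector space, defined by $\mathbf I$-invariant equations. Adjunction gives
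$$\omega_{\mathcal Y}=\bigotimes_j\det(\Lambda_j/\mathfrak ib_j)^{-1}.$$

The two rows of $\Lambda_j$ range over the $\mathfrak o$-duals of two lattices $N',N''$. For $\mathfrak i$ the corresponding lattices are $L_0,L_{-1}$. So the $j$-th factor is
$$\det(L_{j,0}/b_jN')\otimes\det(L_{j,-1}/b_jN'')\otimes\chi_{j,0}^{\,l'-l''},$$
where $l',l''$ are the ranks of the two quotients. The decomposition into rows respects only the torus on the left. This suffices, because linearizations for a connected unipotent group on a reduced scheme are unique.

In the spherical case, $N'=N''$ is homothetic to $N_{r_j}$ and $l''=l'+1$. In the Iwahori case, $N',N''$ are homothetic to $N_{r_j-1},N_{r_j}$ in some order, and $l'=l''$.

Finally, $\varphi^*L=\bigoplus_{i<p}u^i\otimes L$ gives $\det(N_r)^{-1}=\lambda_{j-1,0}^{p-r}\lambda_{j-1,1}^{r}$. Multiplying over $j$ gives $\mathcal L^2$ in both cases. ∎

The same computation shows that in the spherical case $\mathcal L$ comes from the line bundle
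$$\bigotimes_j\det(\operatorname{coker}A_j)\otimes(L_{j,0}/L_{j,1})^{-1}\tag{3.2}$$
on the stack $\mathcal Y$.

Now let $\Lambda$ be spherical, and put $z=\#\{j:r_j=0\}$. If $r_j=0$, the lattice $L_{j-1,1}$ is unconstrained. Forgetting these lattices gives a $(\mathbb P^1)^z$-bundle $\mathcal Y\to\mathcal Y^\flat$.

**Lemma 3.3.** *The map $\mathcal Y^\flat\to\mathcal R$ is quasi-finite on a dense open substack.*

*Proof.* Take $c_j=0$ and work over an algebraically closed field. If $m$ and all $r_j$ vanish, the lattice $(L_{j,0})$ is étale and hence unique.

Otherwise, let $\Delta$ be the product of the leading coefficients of the $\det b_j$. Consider the nonempty open set where $T\neq0$ and $T^2\ne\Delta$. On it, Frobenius has exactly one nonzero eigenvalue mod $u$. Iterating Frobenius on a lift of the eigenvector gives a saturated stable line. In suitable bases,
$$b_j=\begin{pmatrix}\alpha_j&0\\ *&\beta_j\end{pmatrix},$$
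with $\beta_j$ a unit and $\alpha_j$ of valuation $r_j+m$.

Since $T^2\neq\Delta$, the two rank one factors of $D$ are not isomorphic. So $D$ has at most two stable lines. Given the line, both rank one lattices are determined. Any other choice of $L_{j,0}$ is then spanned by $v_1+\xi_jv_2$ and $v_2$, with $\beta_j\varphi(\xi_{j-1})-\alpha_j\xi_j$ integral. Considering the largest pole shows that all $\xi_j$ are integral.

Finally, if $r_j>0$ then $L_{j-1,1}$ is determined as the kernel of $b_j$ mod $u$. ∎

## 4. Tame types and the proofs of Theorems A and B

Let $\pi:Y^\tau\to\operatorname{Spec}R^\tau$ be the projective scheme of Breuil–Kisin modules with descent data of type $\tau$, for which the determinant of Frobenius is a unit times the Eisenstein polynomial. We use the following known results. They are stated in the references over a finite extension of $W$, and they descend to $W$.

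**(F1)** $Y^\tau$ is $W$-flat. The map $\pi$ is an isomorphism over $R^\tau[1/p]$, which is regular. The ring $R^\tau/p$ is versal to a closed algebraic substack of $\mathcal R$ of finite type, through which the mod $p$ Breuil–Kisin stack factors. See [CEGS1, Cor. 4.5.3 and §5].

**(F2)** The reduction of $\sigma(\tau)$ is multiplicity free. The ring $R^\tau/p$ is generically reduced, and its cycle is the sum of the cycles of the $R_\sigma$, over the Jordan–Hölder factors $\sigma$. Each such $\mathcal X(\sigma)$ is dominated by exactly one component of the mod $p$ Breuil–Kisin stack, and the map is birational. See [CEGS2, Thm. 1.1], [CEGS3, Thms. 1.3, 1.4] and [BBH+, Thm. 4.5].

### Scalar types

Here the mod $p$ stack is $\mathcal Y^\flat$ for a spherical lattice with all $r_j=0$ and $m=e$. By Lemma 3.2, its canonical bundle over $R^\tau/p$ is the square of $\mathcal L=\bigotimes\det(\operatorname{coker}A_j)=\bigotimes\lambda_{j,0}^{p-1}$. Theorem 3.1 applies after pullback to $\mathcal Y$. For a character $\sigma$, this defines $(\mathcal Y_\sigma,\mathcal L)$.

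### Non-scalar types

Write the variable of the tame extension as a root of $u$. Locally, a Breuil–Kisin module with descent data has the form
$$\mathfrak M_j=\langle u^{-a_j}v_1,u^{-a'_j}v_2\rangle,$$
where $v_1,v_2$ is a basis of $D_j$. The rational numbers $a_j,a'_j$ are fixed by $\tau$ and satisfy
$$0<a_j-a_j'<1,\qquad\{pa_{j-1},pa'_{j-1}\}\equiv\{a_j,a'_j\}\bmod\mathbb Z.$$
Such bases form an Iwahori torsor. In the cuspidal case, the descent data identify the lattices at $j$ and $j+f$.

Put $r_j-1=\lfloor p(a_{j-1}-a'_{j-1})\rfloor$. For suitable $c_j$ and $\varepsilon_j$, the matrix $z_j=u^{c_j}\Pi^{\varepsilon_j}\mathrm{diag}(u^{r_j-1},1)$ carries $\varphi^*\mathfrak M_{j-1}$ onto $\mathfrak M_j$. So Frobenius is $A_jz_j$, where $A_j$ is integral and upper triangular mod $u$, and $\det A_j$ is a unit times the Eisenstein polynomial.

The special fibre is thus the stack $\mathcal Y$ for an Iwahori lattice with $m=e$. The diagonal entries $x_j,y_j$ of $A_j(0)$ are sections of line bundles on $Y^\tau$, and
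$$x_jy_j=p\cdot\text{unit}.\tag{4.1}$$

For $J\subset\mathbb Z/f$, define $Y_J$ by $x_j=0$ for $j\in J$ and $y_j=0$ for $j\notin J$. On $Y_J$, write $w_j$ for the other one of $x_j,y_j$.

By (2.2), $Y_J$ corresponds to a lattice $\bigoplus\mathrm{Hom}(N_j^J,L_j^J)$. Here $L_j^J$ is $L_0$ or $L_1$, and $N_j^J$ is homothetic to $N_{r_j-1}$ or $N_{r_j}$. After reindexing the chains this lattice is spherical, with $m=e-1$. Its parameter $r_j(J)$ is the distance in the tree from $N^J_j$ to $\varphi^*L^J_{j-1}$. In particular, $Y_J$ is normal.

A *flip at $j$* changes whether $j\in J$, and so switches both $L_j^J$ and $N_j^J$. For $f\ge2$ its effect on the parameters is
$$(r_j,r_{j+1})\longmapsto(r_j\pm1,\ p-r_{j+1}).\tag{4.2}$$

The section $w_j$ maps a line in $N_j^J/uN_j^J$ to the tautological quotient line of $L_j^J/uL_j^J$. Hence:

**(4.3)** If $r_j(J)=0$, then on the corresponding $\mathbb P^1$ the sections $w_{j-1}$ and $w_j$ have degree one, and the other $w_i$ have degree zero. For $f=1$, the single section has degree two.

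### Principal series types

For $\tau=\eta\oplus\eta'$ of principal series, let $v_1$ correspond to $\eta$ for every $j$. Then all $\varepsilon_j=0$, and $\prod x_j$ and $\prod y_j$ are functions on $Y^\tau$. We have
$$\operatorname{div}\Big(\prod_jx_j\Big)=\sum_J|J|\,Y_J.\tag{4.4}$$
We need one more known fact.

**(F3)** The labelling of the $Y_J$ agrees, up to taking complements, with the standard labelling $\sigma_J$ of the Jordan–Hölder factors [CEGS2, §5.4]. Let $\Theta$ be the lattice induced from a $W$-valued character of the Borel subgroup. The cosocles of $\Theta$ and $\Theta^\dagger$ are $\sigma_\varnothing$ and $\sigma_{\mathbb Z/f}$, in some order. One of the two standard intertwining operators between them has cokernel containing each $\sigma_J$ exactly $|J|$ times ([Br, §2], [EGS, §5.2]). This last statement is Stickelberger's formula for the valuation of a Jacobi sum.

Every non-Steinberg weight $\sigma$ that is not a character corresponds to $J=\mathbb Z/f$ for a suitable ordered pair $(\eta,\eta')$. Define $\mathcal Y_\sigma$ to be this component, with $\mathcal L$ given by (3.2). It has the same parameters $r_j$ as $\tau$, and $T=\prod y_j$ on it.

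### Proof of Theorem A

The scheme $Y_\sigma$ is normal, and is projective and birational over $\operatorname{Spec}R_\sigma$. So $H^0(Y_\sigma,\mathcal O)$ is the normalization $\tilde R_\sigma$. Theorem 3.1 gives (2) and the vanishing in (1).

By Lemma 3.2, Grothendieck duality exchanges $R\pi_*\mathcal O$ with $R\pi_*\mathcal L^2$ and preserves $R\pi_*\mathcal L$. All three lie in degree zero. So they are maximal Cohen–Macaulay, and the last is self-dual.

Finally, $\mathcal Y_\sigma$ is smooth over a product of Schubert varieties modulo positive loop groups. Pull back their Bott–Samelson resolutions. The resulting resolution $\theta$ has $R\theta_*\mathcal O=\mathcal O$, and so $R\theta_*\omega=\omega$ by duality. ∎

### Proof of Theorem B

The groups $H^1$ and $H^2$ of the structure sheaf of $Y^\tau_{\mathbb F}$ vanish, so $\operatorname{Pic}Y^\tau=\operatorname{Pic}Y^\tau_{\mathbb F}$. Thus $\mathcal L$ lifts uniquely to a square root of $\omega_{Y^\tau}$.

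Let $n\ge0$. By flatness and Theorem 3.1, $\mathcal L^n$ has no higher cohomology, and $H^0(Y^\tau,\mathcal L^n)/p=H^0(Y^\tau_{\mathbb F},\mathcal L^n)$.

The scheme $Y^\tau$ has regular generic fibre and reduced special fibre, so it is normal. Hence $H^0(Y^\tau,\mathcal O)$ is the normalization of $R^\tau$, and it has reduced special fibre. It is Cohen–Macaulay by duality, as above. For scalar $\tau$, Theorem 3.1(2) and Nakayama's lemma show that it is $R^\tau[T]$. ∎

The proof also shows that $\mathcal L$ is globally generated on $Y^\tau$, and that $H^0(Y^\tau,\mathcal L)$ is self-dual and maximal Cohen–Macaulay.

## 5. Two-torsion in the class group

Let $Y=Y^\tau\otimes R_\infty$, and let $\tilde R=H^0(Y,\mathcal O)$ be the normalization of $R^\tau_\infty$. Everything above applies to $Y$, because adjoining variables preserves versality.

The local rings of $Y$ are complete intersections. By (2.2) and Lemma 2.4, any $n$ of the sections $w_j$ cut out a reduced subscheme of codimension $n$ in $Y_J$. Together with (4.1) and the normality of $Y_J$, this gives two facts.

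* $Y$ is regular in codimension two. This also holds for scalar $\tau$, where $Y_{\mathbb F}$ is normal.
* At a generic point of $Y_J\cap\{w_i=w_j=0\}$ with $i\neq j$, the completed local ring of $Y$ is $O'[[x_i,y_i,x_j,y_j]]/(x_iy_i-p,\ x_jy_j-p)$, where $O'$ is a Cohen ring. This is an ordinary double point. Its class group is $\mathbb Z$, and each of the four branches of $p=0$ is a generator.

For an irreducible component $E$ of $Y_J$, put $z(E)=\#\{j:r_j(J)=0\}$. By Lemma 3.3, the image of $E$ in $\operatorname{Spec}\tilde R$ has codimension $1+z(E)$.

**Proposition 5.1.** *A class in $\mathrm{Cl}(\tilde R)[2]$ which is trivial at every point of codimension two is zero. For scalar $\tau$, $\mathrm{Cl}(\tilde R)[2]=0$.*

*Proof.* Represent the class by a divisor $Z$ with $2Z=\operatorname{div}(g)$. We claim that $g$ has even valuation along every prime divisor of $Y$.

This is clear for non-exceptional divisors, and for scalar $\tau$ there are no others. If $z(E)=1$, the centre of $E$ has codimension two. By hypothesis $g$ is a unit times a square there, so $v_E(g)$ is even.

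For $z(E)\ge2$ we use lexicographic induction on the pair
$$\big(z(E),\ \#\{j:r_j(J)=p\}\big).$$
Choose $i\ne j$ with $r_i(J)=r_j(J)=0$. By (4.3), the divisors of $w_i$ and $w_j$ have nonzero intersection class on a fibre $(\mathbb P^1)^{z(E)}\subset E$. So $E$ contains one of the ordinary double points described above. The class group at that point shows that the valuations of $g$ along the four branches have even sum.

The other three branches arise by flipping at $i$, at $j$, or at both. By (4.2), a flip at a zero sends $(0,r)$ to $(1,p-r)$, which lowers the pair. A double flip at adjacent zeros removes both zeros and creates at most one. So the induction hypothesis applies to all three branches, and the claim follows.

The normalized double cover of $Y$ defined by $\sqrt g$ is therefore étale in codimension one. Regular local rings of dimension two and complete intersections of dimension at least three are pure [SGA2, X.3.4]. So the cover is étale.

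By Theorem 3.1(3) and proper base change, the cover comes from an étale cover of $\operatorname{Spec}\tilde R$. Thus $g$ is a unit times a square, and $Z$ is principal. ∎

Write $Z_\sigma$ for the reduced divisor of $\operatorname{Spec}\tilde R$ lying over $\operatorname{Spec}R_{\sigma,\infty}$.

**Lemma 5.2.** *Let $\tau$ be non-scalar, and let $\mathfrak q$ be a singular point of $\operatorname{Spec}\tilde R$ of codimension two.*

1. *Suppose $f\ge2$. Exactly two of the divisors $Z_\sigma$ pass through $\mathfrak q$, say those for distinct weights $\sigma,\sigma'$. For some $\ell\ge2$ there is an isomorphism $\mathrm{Cl}(\tilde R_{\mathfrak q})\cong\mathbb Z/\ell$ sending $Z_\sigma,Z_{\sigma'},\omega$ to $1,-1,0$. If $\tau$ is of principal series, with $\sigma=\sigma_J$ and $\sigma'=\sigma_{J'}$, then $|J|-|J'|=\pm\ell$.*
2. *Suppose $f=1$. Then $\tau$ is cuspidal, $\sigma(\tau)$ has irreducible reduction, and $\mathrm{Cl}(\tilde R_{\mathfrak q})$ has order at most two.*

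*Proof.* The scheme $Y_{\mathfrak q}$ is a resolution of $\operatorname{Spec}\tilde R_{\mathfrak q}$ with $H^1(Y_{\mathfrak q},\mathcal O)=0$. So line bundles on it are determined by their degrees on the exceptional curves [Li, Thm. 12.1].

Each exceptional curve $C$ comes from a component $E$ with $z(E)=1$, and so is a projective line over a field. By (4.3), it meets the rest of the reduced divisor $p=0$ in degree two. Hence $C^2=-2$ and $\omega\cdot C=0$.

Let $f\ge2$. Each curve meets the rest of this divisor transversally at two distinct rational points. So the curves form a chain $C_1,\dots,C_{\ell-1}$ over a common field, whose ends meet non-exceptional components $C_0$ and $C_\ell$. Let $J_n$ be the label of $C_n$.

By (4.2) and (4.3), after orienting the chain, the labels are obtained by flips at $\ell$ consecutive indices. At each interior step, the unique zero parameter advances by $(0,p)\mapsto(1,0)$. It cannot return to a position it has left, since the parameter there is $1\ne p$. Thus $\ell\le f+1<2f$.

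Some index is therefore flipped exactly once, so $J_0\ne J_\ell$. By (F2) the corresponding weights are distinct. The intersection matrix has type $A_{\ell-1}$, which gives the stated class group.

For principal series $\tau$, intersecting (4.4) with $C_n$ gives $|J_{n-1}|-2|J_n|+|J_{n+1}|=0$. Consecutive cardinalities differ by one, so $|J_0|-|J_\ell|=\pm\ell$.

Let $f=1$. There are only two labels, and one of them is exceptional. So there is a single Jordan–Hölder factor. As $Y_J$ is normal and the fibre is connected, there is a single exceptional curve, and the class group embeds in $\mathbb Z/2$. In the principal series case the unique section $w_j$ would be a function, contradicting (4.3). ∎

## 6. Proof of Theorem C

By (F1) and (F2), $R^\tau_\infty$ is regular in codimension one. A maximal Cohen–Macaulay module is the intersection of its localizations in codimension one. So $M(\Theta)$ is a reflexive $\tilde R$-module of rank one; compare [KS, §5].

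### Scalar types

Both $M(\Theta)$ and $H^0(Y,\mathcal L)$ are self-dual, so they are isomorphic by Proposition 5.1. This proves (2). Reducing mod $p$ proves (1) for characters $\sigma$.

### Varying the lattice

Let $\tau$ be non-scalar, and fix a lattice $\Theta_0$. For a Jordan–Hölder factor $\sigma$, define $n_\sigma$ by $n_\sigma(\Theta_0)=0$ and
$$n_\sigma(\Theta)-n_\sigma(\Theta')=[\Theta/\Theta':\sigma]\qquad(\Theta'\subset\Theta).$$
This integer records the position of the rank one lattice $\mathrm{Hom}(P_\sigma,\Theta)$, where $P_\sigma$ is the projective cover of $\sigma$. Hence $n_\sigma(\Theta+\Theta')=\max(n_\sigma(\Theta),n_\sigma(\Theta'))$.

By (M1), (M2) and (F2), $M(\sigma)$ has length one at each generic point of $Z_\sigma$. Exactness gives
$$M(\Theta)=M(\Theta_0)\Big(\sum_\sigma n_\sigma(\Theta)Z_\sigma\Big)\subset M(\Theta_0)[1/p].\tag{6.1}$$
So the restriction of $M$ to lattices is determined by the class of $M(\Theta_0)$. By (M3), twice this class is independent of $M$.

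### The class in codimension two, for $f\ge2$

Take $\mathfrak q,\sigma,\sigma',\ell$ as in Lemma 5.2(1), and put $t=n_\sigma-n_{\sigma'}$. For some $m_0$ we have
$$[M(\Theta)_{\mathfrak q}]=m_0+t(\Theta)\quad\text{in }\mathbb Z/\ell.$$
The operation $\dagger$ reverses inclusions and fixes each Serre weight. So $t(\Theta)+t(\Theta^\dagger)$ is a constant $c$, and (M3) gives $2m_0+c\equiv0\bmod\ell$. For odd $\ell$, this determines $m_0$.

Let $\ell$ be even, so that $c$ is even. Along a composition series between two lattices, $t$ changes by at most one at each step. It does change at a step with factor $\sigma$, so $t$ is not constant. Its values are symmetric about $c/2$. There are therefore lattices with
$$t(\Theta_-)<t(\Theta)=c/2<t(\Theta_+).$$
Rescale them so that $n_\sigma(\Theta_+)=n_\sigma(\Theta)$ and $n_{\sigma'}(\Theta_-)=n_{\sigma'}(\Theta)$. By (6.1) and exactness,
$$M(\Theta)_{\mathfrak q}=M(\Theta_++\Theta_-)_{\mathfrak q}=M(\Theta_+)_{\mathfrak q}+M(\Theta_-)_{\mathfrak q}.$$
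This is a sum of two proper submodules, so it is not cyclic. Its class is killed by two, and so equals $\ell/2$. Thus $m_0=(\ell-c)/2$.

In both cases, the class at $\mathfrak q$ is independent of $M$.

### Principal series types and part (1)

Let $\Theta$ be an induced lattice. By (F3), (4.4) and (6.1), we have $M(\Theta)\cong M(\Theta^\dagger)$. So $M(\Theta)$ is self-dual.

Let $\mathfrak q$ be a singular point of codimension two; by Lemma 5.2 this forces $f\ge2$. That lemma and (F3) give $2t(\Theta)-c=\pm\ell$. The formulas above then show that $M(\Theta)_{\mathfrak q}$ is free, for either parity of $\ell$. The module $H^0(Y,\mathcal L)_{\mathfrak q}$ is also free, since $\mathcal L$ has degree zero on the exceptional curves. Proposition 5.1 gives
$$M(\Theta)\cong H^0(Y,\mathcal L).\tag{6.2}$$

Now let $\sigma$ be a non-Steinberg weight which is not a character. Choose $\tau$ as in the definition of $\mathcal Y_\sigma$, and an induced lattice $\Theta$ surjecting onto $\sigma$. Then $M(\sigma)$ is a quotient of $M(\Theta)$ which is torsion free of rank one over $R_{\sigma,\infty}$. So it is the image of
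$$H^0(Y,\mathcal L)\longrightarrow H^0(Y_{\sigma,\infty},\mathcal L).$$

This image is stable under $\tilde R_{\sigma,\infty}=R_{\sigma,\infty}[T]$, because $T$ lifts to $\prod y_j$. It generates $\mathcal L$, so it agrees with the target in codimension one. Both modules are maximal Cohen–Macaulay, so they are equal. This proves (1).

### Part (2)

It remains to determine the class at a point $\mathfrak q$ as in Lemma 5.2(2). Here $\Theta/p=\sigma$ is irreducible.

Suppose $M(\Theta)_{\mathfrak q}$ were free. Then $M(\sigma)_{\mathfrak q}\cong\tilde R_{\mathfrak q}/p$. This ring is reduced by Theorem B, and by (1) it is a module over its own normalization. It would therefore be a discrete valuation ring, and $\tilde R_{\mathfrak q}$ would be regular. This is a contradiction, so the class is the unique nonzero element of $\mathrm{Cl}(\tilde R_{\mathfrak q})$.

Now let $M,M'$ be two functors, over $R^\square[[\mathbf x]]$ and $R^\square[[\mathbf x']]$ respectively. Base change both to $R^\square[[\mathbf x,\mathbf x']]$. The classes of their values at $\Theta_0$ differ by a 2-torsion class which is trivial in codimension two. By Proposition 5.1 and (6.1), the two functors are isomorphic on lattices.

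Setting $\mathbf x'=0$ gives $M\cong(M'/\mathbf x')\otimes R^\square[[\mathbf x]]$. So $M_0=M'/\mathbf x'$ works for every $M$. ∎

## 7. The global setting and the proof of Corollary D

Let $p\ge7$. Let $F$ be a totally real field with a single place $v$ above $p$, with $F_v=K$ and $[F(\zeta_p):F]>2$. Let $\mathbb B/F$ be a totally definite quaternion algebra split at $v$.

Let $\bar r:G_F\to\mathrm{GL}_2(\mathbb F)$ be modular, and put $\bar\rho=\bar r|_{G_K}$. We assume:

* $\bar r|_{G_{F(\zeta_p)}}$ is absolutely irreducible;
* $\bar r$ is unipotent on inertia away from $p$;
* $\bar r$ is ramified at every finite place where $\mathbb B$ is ramified.

Take the level away from $v$ to be Iwahori where $\bar r$ is ramified and $\mathbb B$ is split, and maximal elsewhere. Let $\psi$ be the Teichmüller lift of the central character determined by $\bar r$. Let $\widehat H$ be the completed space of $W$-valued automorphic forms of this level and central character, localized at the ideal $\mathfrak m_{\bar r}$ of the Hecke algebra away from $p$.

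The standard patching construction ([Ki], [GK], [EGS, §6]) gives a power series ring $S_\infty$ and an exact functor $M$. We add one variable to free the determinant. The module $M(\Theta)$ is finite free over $S_\infty$, and modulo the augmentation ideal it is dual to $\mathrm{Hom}_{\mathrm{GL}_2(\mathcal O_K)}(\Theta,\widehat H)$. The analogous statements hold mod $p$. The minimal lifting rings away from $p$ are formally smooth, so $R_\infty$ is a power series ring over $R^\square$.

We recall why the axioms hold.

*(M1).* Every component of $R^\tau_\infty$ lies in the support, because potentially Barsotti–Tate representations are potentially diagonalizable ([GK, Lem. 4.4.1], [BLGGT, Thm. 4.4.1]). The rank is one by classical multiplicity one.

*(M2).* The module $M(\sigma)$ is free over $S_\infty/p$. Each non-Steinberg $\sigma$ is a virtual sum of reductions of tame types [CEGS3, Lem. 5.1]. So by (M1) and (F2), the cycle of $M(\sigma)$ is the reduced cycle of $R_{\sigma,\infty}$. Having no embedded primes, $M(\sigma)$ is a module over that ring.

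*(M3).* This is Manning's argument [Ma, §4]. At Taylor–Wiles level $Q$, pair the forms of types $\Theta$ and $\Theta^\dagger$ by
$$\langle\phi,\phi'\rangle=\sum_g|\Gamma_g|^{-1}\big(\phi(g),\phi'(gw_Q)\big)\,\psi(\mathrm{Nrd}\,g)^{-1}.$$
Here $g$ runs over double cosets modulo the centre, the stabilizers $\Gamma_g$ have order prime to $p$, and $w_Q$ is the Atkin–Lehner element. The pairing is perfect, and the Hecke and diamond operators are self-adjoint for it. The group ring of the diamond operators is Gorenstein, so $W$-duality agrees with duality over that ring. Patching gives $M(\Theta^\dagger)\cong\mathrm{Hom}_{S_\infty}(M(\Theta),S_\infty)$, which is (M3).

*Proof of Corollary D.* We have
$$\mu=\dim\mathrm{Hom}_{\mathrm{GL}_2(\mathcal O_K)}\big(\sigma,(\widehat H/p)[\mathfrak m_{\bar r}]\big)=\dim M(\sigma)\otimes_{R_\infty}\mathbb F.$$
So (1) follows from Theorem C(1).

(2) Suppose $\mathcal L(\sigma)_{\bar\rho}$ is cyclic. Then it is isomorphic to $R_\sigma$. It is a faithful $\tilde R_\sigma$-module and is self-dual, so $R_\sigma$ is normal and Gorenstein.

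Conversely, suppose $R_\sigma$ is normal and Gorenstein. Then $H^0(Y_\sigma,\mathcal L^2)=\omega_{R_\sigma}$ is free, so the globally generated bundle $\mathcal L^2$ is trivial. Theorem 3.1(3) and the Kummer sequence give $\operatorname{Pic}(Y_\sigma)[2]=0$. So $\mathcal L$ is trivial and $\mu=1$.

(3) Twist so that $\sigma$ is trivial, and work over $\overline{\mathbb F}$. Frobenius has matrix $\left(\begin{smallmatrix}0&au^s\\1&0\end{smallmatrix}\right)$. It induces a map $\Phi$ of the Bruhat–Tits tree which multiplies distances by $p$. The closed fibre of $Y_\sigma$ consists of the vertices $x$ of a fixed parity with $d(x,\Phi x)\le e$.

The vertex $\langle v_1,u^iv_2\rangle$ is moved a distance $|s+(p+1)i|$. So some vertex $x_0$ is moved at most $(p+1)/2$. A vertex within distance $n$ of $x_0$ is then moved at most $(p+1)(n+\frac12)$.

We may assume $e/(p+1)>5/2$. Then the closed fibre contains a Schubert variety $\mathrm{Gr}_{\le n}$ with $n>e/(p+1)-5/2$. By Proposition 2.2 and the lifting of Plücker sections, $\mathcal L(\sigma)_{\bar\rho}\otimes\overline{\mathbb F}$ surjects onto $H^0(\mathrm{Gr}_{\le n},\lambda^{p-1})$. This space has dimension $p^n$ by the Demazure character formula [FL].

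For the last assertion, let $\rho:R^\tau\to W'$ be the local Galois representation of the eigenform, where $W'$ is its coefficient ring. Let $\Theta'$ be the lattice in $\sigma(\tau)\otimes W'$ cut out by its eigenspace in $\widehat H\otimes W'$. By Theorem C(2),
$$\mathrm{Hom}_{\mathrm{GL}_2(k)}(\Theta,\Theta')\cong\mathrm{Hom}_{R^\tau}(M_0(\Theta),W'),$$
naturally in $\Theta$, where $R^\tau$ acts on $W'$ through $\rho$.

Every map $P_\sigma\to\Theta'$ factors through a $W$-lattice in $\sigma(\tau)$, because the reduction of $\sigma(\tau)$ is multiplicity free. So $\Theta'$ is the sum of the images of the maps on the left. Its homothety class therefore depends only on $\rho$. ∎

**Example.** Take a semistable elliptic curve over $\mathbb Q$ with good supersingular reduction at $p\ge7$ and surjective mod $p$ representation. Let $F$ be the layer of degree $p^n$ of the cyclotomic $\mathbb Z_p$-extension. Let $\mathbb B$ be ramified at one finite place where $\bar r$ is ramified. Then the mod $p$ eigenspace of the curve, in parallel weight two and at minimal level, has dimension at least $p^{\,p^n/(p+1)-5/2}$.

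## References

* [Bao] C. Bao, *Applications of patching the coherent cohomology of modular curves*, arXiv:2604.12830.
* [BBH+] R. Bellovin et al., *Irregular loci in the Emerton–Gee stack for GL₂*, J. reine angew. Math. (2024).
* [BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. (2014).
* [Br] C. Breuil, *Sur un problème de compatibilité local-global modulo p pour GL₂*, J. reine angew. Math. (2014).
* [CEGS1] A. Caraiani, M. Emerton, T. Gee, D. Savitt, *Local geometry of moduli stacks of two-dimensional Galois representations*, arXiv:2207.14337.
* [CEGS2] The same authors, *Components of moduli stacks of two-dimensional Galois representations*, Forum Math. Sigma (2024).
* [CEGS3] The same authors, *The geometric Breuil–Mézard conjecture for two-dimensional potentially Barsotti–Tate Galois representations*, Algebra Number Theory (2025).
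* [Ch] H. Chan, *Breuil's lattice conjecture for GL₂(K)*, arXiv:2512.00178.
* [CP] V. Chari, A. Pressley, *Weyl modules for classical and quantum affine algebras*, Represent. Theory (2001).
* [DEG] A. Dotto, M. Emerton, T. Gee, *A categorical p-adic Langlands correspondence for GL₂(ℚₚ)*, arXiv:2603.26887.
* [EGH] M. Emerton, T. Gee, E. Hellmann, *An introduction to the categorical p-adic Langlands program*, arXiv:2210.01404.
* [EGS] M. Emerton, T. Gee, D. Savitt, *Lattices in the cohomology of Shimura curves*, Invent. Math. (2015).
* [Fa] G. Faltings, *Algebraic loop groups and moduli spaces of bundles*, J. Eur. Math. Soc. (2003).
* [FL] G. Fourier, P. Littelmann, *Tensor product structure of affine Demazure modules and limit constructions*, Nagoya Math. J. (2006).
* [GK] T. Gee, M. Kisin, *The Breuil–Mézard conjecture for potentially Barsotti–Tate representations*, Forum Math. Pi (2014).
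* [GKKSW] A. Guzman, K. Kansal, I. Kountouridis, B. Savoie, X. Wang, *Smoothness of components of the Emerton–Gee stack for GL₂*, Trans. Amer. Math. Soc. (2024).
* [Im] N. Imai, *On the connected components of moduli spaces of finite flat models*, Amer. J. Math. (2010).
* [Ke] G. Kempf, *On the collapsing of homogeneous bundles*, Invent. Math. (1976).
* [Ki] M. Kisin, *Moduli of finite flat group schemes, and modularity*, Ann. of Math. (2009).
* [KS] K. Kansal, B. Savoie, *Non-generic components of the Emerton–Gee stack for GL₂*, arXiv:2407.07883.
* [LHMM] B. V. Le Hung, A. Mézard, S. Morra, *Local model theory for non-generic tame potentially Barsotti–Tate deformation rings*, arXiv:2311.16617.
* [Li] J. Lipman, *Rational singularities, with applications to algebraic surfaces and unique factorization*, Publ. Math. IHÉS (1969).
* [Ma] J. Manning, *Patching and multiplicity 2ᵏ for Shimura curves*, Algebra Number Theory (2021).
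* [PR] G. Pappas, M. Rapoport, *Φ-modules and coefficient spaces*, Mosc. Math. J. (2009).
* [SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*.
* [Sn] A. Snowden, *Singularities of ordinary deformation rings*, Math. Z. (2018).
* [Te] C. Teleman, *Borel–Weil–Bott theory on the moduli stack of G-bundles over a curve*, Invent. Math. (1998).
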